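\documentclass{amsart}

\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,bm,booktabs,mathpazo,microtype}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\bl}{\bm{\ell}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{Pruned quadrangulations and the length spectrum of Brownian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Budd and Lions that the length spectrum of the Brownian surface of genus $g$, multiplied by $(80g)^{1/4}$, converges to the Poisson process found by Mirzakhani and Petri for hyperbolic surfaces. The proof passes from quadrangulations to their pruned cores. The pruned counts satisfy a cut-and-join recursion and an exact analogue of Mirzakhani's integration formula.
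\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 2017 Mirzakhani and Petri \cite{MP} found the law of the short closed geodesics on a Weil--Petersson random hyperbolic surface of large genus. The lengths of the primitive ones converge to the Poisson point process $\mathcal P$ on $[0,\infty)$ with intensity
\begin{equation}\label{eq:intensity}
\frac{\cosh t-1}{t}\,\dd t .
\end{equation}
The same process has since appeared for one-face maps \cite{JL} and for metric ribbon graphs \cite{BGL}. This paper concerns Brownian surfaces, which are fractals of dimension four.

By a \emph{quadrangulation} we mean a map on a closed oriented surface whose faces have degree four and whose vertices are coloured black and white, with neighbours coloured differently. Take a uniform rooted quadrangulation of genus $g$ with $n$ faces and give each edge length $(\frac{9}{8n})^{1/4}$. Its limit as $n\to\infty$ is the \emph{Brownian surface} $S_g$ of unit area \cite{BM}.

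\begin{definition}
The \emph{length} of a free homotopy class of loops in $S_g$ is the infimum of the lengths of its members. The \emph{length spectrum} $\Xi_g$ is the multiset of lengths of the non-trivial classes that are primitive, that is, not proper powers. A class and its reverse are counted once.
\end{definition}

\begin{theorem}\label{th:main}
The following hold as $g\to\infty$.
\begin{itemize}
\item[(i)] The point process $(80g)^{1/4}\,\Xi_g$ on $[0,\infty)$ converges in distribution to $\mathcal P$.
\item[(ii)] Let $\delta<\frac14$. With probability tending to one, the primitive classes of length at most $\delta\,(80g)^{-1/4}\log g$ are simple, non-separating and pairwise disjoint.
\end{itemize}
\end{theorem}

In particular, the probability that the systole of $S_g$ exceeds $(80g)^{-1/4}s$ tends to $\exp\left(-\int_0^s\frac{\cosh t-1}{t}\,\dd t\right)$.

Part (i), including the constant $80$, was conjectured by Budd and Lions \cite{BL}, whose paper is the closest earlier work. They proved the corresponding limit for tight geodesics on hyperbolic surfaces with a random number of cusps much larger than $g^3$. They predicted the constant from the convergence of punctured hyperbolic spheres to the Brownian sphere \cite{BuC}. In genus one, Guitter \cite{Gui} computed the law of the shortest non-contractible loop through a random point of a large quadrangulation. We know of no earlier limit law for $\Xi_g$.

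Our method is the pruning of Do and Norbury \cite{DN}. They strip the trees from the graphs in an enumerative problem and count the cores that remain. This amounts to expanding the generating function in a rational parameter, and the cores obey a more tractable recursion than the original graphs. We apply this to quadrangulations with \emph{holes}, which are labelled faces of arbitrary even degree, regarded as removed from the surface.

\begin{definition}\label{def:pruned}
A quadrangulation with holes is \emph{pruned} if the boundary of each hole is a shortest closed walk in its free homotopy class. Let $N_{g,k}(\ell_1,\ldots,\ell_k)$ count pruned quadrangulations of genus $g$ with $k$ holes of degrees $2\ell_1,\ldots,2\ell_k$. One with $n$ quadrangles has weight $q^n/|\Aut|$.
\end{definition}

When there are no quadrangles, the condition says that no vertex has degree one, as for the pruned Belyi Hurwitz numbers of \cite{DN}. In general these are the maps with \emph{tight boundaries} of Bouttier, Guitter and Miermont \cite{BGM1,BGM2}, who proved the pruning correspondence for them. Our main tool says that pruned counts can be glued along curves, as Weil--Petersson volumes are in Mirzakhani's integration formula \cite{Mir1}. Let $R=1+3q+\cdots$ be the series that solves $R=1+3qR^2$.

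\begin{theorem}\label{th:integration}
Fix a topological type of oriented multicurve $(\gamma_1,\ldots,\gamma_k)$ on a closed surface of genus $g\geq2$, and fix positive integers $\ell_1,\ldots,\ell_k$. Then
\[
\sum_{(D,\Gamma)}\frac{q^{n(D)}}{|\Aut(D,\Gamma)|}=\prod_{i=1}^k\frac{\ell_i}{R^{2\ell_i}}\;\prod_P N_{g_P,k_P}(\bl_P).
\]
The sum is over isomorphism classes of admissible pairs in which $\Gamma$ has the given type and $\gamma_i$ has length $2\ell_i$, and $1/\infty=0$. The last product is over the pieces $P$ into which $\Gamma$ cuts the surface, where $P$ has genus $g_P$ and $k_P$ boundary components with half-lengths $\bl_P$.
\end{theorem}

Admissible pairs are defined in Section~\ref{sec:integration}. They include every quadrangulation $D$, with $n(D)$ faces, equipped with a multicurve. They also include some degenerate objects, whose contribution is non-negative and will be negligible in our application.

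\begin{example}
Cut a surface of genus two into two pairs of pants. Example~\ref{ex:pants} gives $N_{0,3}(\bl)=2R^{\ell_1+\ell_2+\ell_3-1}/\sqrt{1-12q}$, so the right side of Theorem~\ref{th:integration} is
\[
\frac{4\,\ell_1\ell_2\ell_3}{R^2(1-12q)}.
\]
The pruned counts grow exponentially with the lengths, and this growth cancels exactly.
\end{example}

The difficulty in Theorem~\ref{th:integration} is that a homotopy class can have exponentially many shortest representatives. We count all disjoint families of them, with signs. These families are the cells of a contractible complex, so the signed count is an Euler characteristic. This device is modelled on the Kakimizu complex of a knot \cite{PS} and on Cartier--Foata inversion \cite{CF}, and the complex is built from Dunwoody's tracks \cite{Dun}. At $q=0$ the formula is a bicoloured version of the count of square-tiled surfaces in \cite{DGZZ}.

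Section~\ref{sec:quad} recalls the results on quadrangulations that we need. Section~\ref{sec:pruned} treats the pruned counts, and Section~\ref{sec:integration} proves Theorem~\ref{th:integration}. In Section~\ref{sec:spectrum} we deduce Theorem~\ref{th:main} by the method of moments, following \cite{MP,BL}.

\section{Quadrangulations}\label{sec:quad}

Cutting and gluing are easiest to describe in the dual picture. Surfaces are compact, connected and oriented, homeomorphisms preserve orientation, and curves are taken in general position.

\begin{definition}
A \emph{diagram} on a surface $\Sigma$ is a finite union $D$ of closed curves and of arcs with ends on $\partial\Sigma$, together with a black and white colouring of the \emph{regions} of $\Sigma\setminus D$ that changes across $D$.
\begin{itemize}
\item The double points of $D$ are its \emph{crossings}, and $n(D)$ is their number. They divide $D$ into \emph{edges}, apart from closed curves without crossings, which we call \emph{circles}.
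\item The \emph{length} $|\beta|$ of a path or closed curve $\beta$ is the number of times it meets $D$. The length of a free homotopy class is the least length of a member.
\item The diagram is \emph{cellular} if every region is simply connected.
\end{itemize}
\end{definition}

Placing a vertex in each region identifies cellular diagrams, up to homeomorphism, with quadrangulations that have one hole for each component of $\partial\Sigma$. Crossings become quadrangles, and the lengths of homotopy classes are preserved.

Let $M_{g,k}(\mu_1,\ldots,\mu_k)$ be the sum of $q^{n(D)}/|\Aut D|$ over all cellular diagrams of genus $g$ with labelled boundary components of lengths $2\mu_1,\ldots,2\mu_k$. Let $Q_g(n)$ be the number of quadrangulations of genus $g$ with $n$ faces and a root edge. A hole of degree two collapses to an edge, so
\begin{equation}\label{eq:digons}
M_{g,k}(1,\ldots,1)=\sum_{n\geq1}\frac{Q_g(n)}{2n}\,2n(2n+1)\cdots(2n+k-1)\,q^n,
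\end{equation}
with an additional constant term $(k-1)!$ when $g=0$ and $k\geq 1$.

We will use three known results. The first is asymptotic enumeration.

\begin{proposition}[\cite{BC,BGR}]\label{prop:tg}
For each $g\geq0$ there is $t_g>0$ such that $Q_g(n)\sim t_g\,n^{5(g-1)/2}\,12^n$ as $n\to\infty$. There is $\kappa_0>0$ such that $t_g\sim\kappa_0\,(1440g/e)^{-g/2}$ as $g\to\infty$.
\end{proposition}

The second is Tutte's recursion, obtained by deleting a root edge; see \cite{KZ} for the bipartite case in all genera. Define multilinear forms on polynomials in $x$ by
\[
\langle x^{\mu_1},\ldots,x^{\mu_k}\rangle_g=\mu_1\cdots\mu_k\,M_{g,k}(\mu_1,\ldots,\mu_k).
\]
They vanish when an argument is constant, except that $\langle1\rangle_0=1$. For a polynomial $f$ we write $\frac{f(x)-f(x')}{x-x'}=f_{(1)}(x)f_{(2)}(x')$, with summation implied.

\begin{proposition}[Tutte's recursion]\label{prop:tutte}
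Let $S=\{2,\ldots,k\}$, let $h_S=(h_2,\ldots,h_k)$ be polynomials, and suppose that $f(0)=0$. Then
\[
\langle(1-qx)f,h_S\rangle_g=\sum_{j\in S}\langle fh_j',h_{S\setminus j}\rangle_g+\langle f_{(1)},f_{(2)},h_S\rangle_{g-1}+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=S}}\langle f_{(1)},h_I\rangle_{g_1}\langle f_{(2)},h_J\rangle_{g_2}.
\]
The solution for discs \cite{BIPZ} is
\begin{equation}\label{eq:disc}
2\sum_{\mu\geq0}\langle x^\mu\rangle_0\,x^{-\mu-1}=1-qx-y,\qquad y=(1-2qR-qx)\sqrt{1-4R/x}.
\end{equation}
\end{proposition}

The series \eqref{eq:digons} converge for $|q|<\frac1{12}$. Solving Tutte's recursion for $q\langle xf,h_S\rangle_g$ shows, by induction on $\sum\mu_i$, that every $M_{g,k}(\bm\mu)$ does too.

The third result is the scaling limit.

\begin{theorem}[\cite{Bet,BM}]\label{th:BM}
A uniform rooted quadrangulation of genus $g$ with $n$ faces, with its graph distance multiplied by $(\frac9{8n})^{1/4}$, converges in distribution to $S_g$ in the Gromov--Hausdorff topology. Almost surely $S_g$ is a geodesic space homeomorphic to the closed surface of genus $g$.
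\end{theorem}

\section{Pruned quadrangulations}\label{sec:pruned}

\subsection{The pruning correspondence}

To prune a hole, consider the shortest curves homotopic to it, cut along the one nearest to the hole, and discard the resulting annulus. Counting the annuli gives the following relation.

\begin{proposition}[\cite{BGM2}]\label{prop:pruning}
For $k\geq1$ and $(g,k)\neq(0,1)$,
\[
M_{g,k}(\bm\mu)\prod_{i=1}^k\mu_i=\sum_{1\leq\ell_i\leq\mu_i}N_{g,k}(\bl)\prod_{i=1}^k\ell_i\binom{2\mu_i}{\mu_i-\ell_i}R^{\mu_i-\ell_i}.
\]
Moreover, $N_{0,2}(\ell_1,\ell_2)=\delta_{\ell_1,\ell_2}\,R^{2\ell_1}/\ell_1$.
\end{proposition}

The decomposition in \cite{BGM2} is carried out for uncoloured maps. It restricts to our setting because the discarded annuli are planar with even faces, so a colouring of the core extends uniquely.

The relation is triangular, so the $N_{g,k}(\bl)$ also converge for $|q|<\frac1{12}$. We normalise them by
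\[
\hN_{g,k}(\bl)=N_{g,k}(\bl)\prod_{i=1}^k\ell_iR^{-\ell_i},\qquad \hN_{g,0}=M_{g,0},
\]
and we set $\hN_{g,k}(\bl)=0$ if some $\ell_i=0$. Introduce the rational parameter $z$ by $x=R(z+2+z^{-1})$. Then $e_\ell=z^\ell+z^{-\ell}$ is a polynomial in $x$, and Proposition~\ref{prop:pruning} says that
\begin{equation}\label{eq:chebyshev}
\hN_{g,k}(\ell_1,\ldots,\ell_k)=\langle e_{\ell_1},\ldots,e_{\ell_k}\rangle_g.
\end{equation}

\subsection{Cut-and-join recursion}

For $0<q<\frac1{12}$, define $\alpha>0$ by $2\cosh\alpha=\frac1{qR}-4$. Since $1-6qR=\sqrt{1-12q}$, we have
\begin{equation}\label{eq:alpha}
R\to2\quad\text{and}\quad\alpha^4\sim36(1-12q)\qquad\text{as }q\to\tfrac1{12}.
\end{equation}
We write $a_+=\max(a,0)$. At $q=0$, the next result is a bipartite form of Norbury's recursion \cite{Nor}.

\begin{proposition}[Cut-and-join recursion for pruned quadrangulations]\label{prop:recursion}
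Let $2g-2+k>0$, $\ell\geq1$ and $\bm m=(m_2,\ldots,m_k)$. Then
\[
qR^2\left[2\cosh\alpha\;\hN_{g,k}(\ell,\bm m)-\hN_{g,k}(\ell+1,\bm m)-\hN_{g,k}(\ell-1,\bm m)\right]=F_{g,k}(\ell,\bm m),
\]
where
\begin{align*}
F_{g,k}(\ell,\bm m)={}&\sum_{j\in S}m_j\sum_{a\geq1}\left[(\ell+m_j-a)_+-(|\ell-m_j|-a)_+\right]\hN_{g,k-1}(a,\bm m_{S\setminus j})\\
&+\sum_{a,b\geq1}(\ell-a-b)_+\Bigg[\hN_{g-1,k+1}(a,b,\bm m)+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=S}}\hN_{g_1,|I|+1}(a,\bm m_I)\,\hN_{g_2,|J|+1}(b,\bm m_J)\Bigg].
\end{align*}
Here $\hN_{0,1}=0$ and $\hN_{0,2}(a,b)=a\,\delta_{a,b}$.
\end{proposition}

\begin{example}\label{ex:pants}
One finds $F_{0,3}(\ell,m_2,m_3)=2\ell m_2m_3$. By \eqref{eq:digons},
\[
M_{0,3}(1,1,1)=\left(2q\tfrac{\dd}{\dd q}+2\right)R^2=\frac{2R^2}{\sqrt{1-12q}}.
\]
The recursion then gives $\hN_{0,3}(\bl)=2\ell_1\ell_2\ell_3/(R\sqrt{1-12q})$, in agreement with \cite{BGM1}.
\end{example}

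\begin{proof}[Proof of Proposition~\ref{prop:recursion}]
Apply Proposition~\ref{prop:tutte} with $h_j=e_{m_j}$ and
\[
f=\frac{z+1}{z-1}\,(z^\ell-z^{-\ell})=e_\ell+2e_{\ell-1}+\cdots+2e_1+2.
\]
This vanishes at $z=-1$, which is $x=0$. There are three kinds of term.

\begin{itemize}
\item \emph{Terms containing a disc.} Move these to the left. By \eqref{eq:disc}, the left side becomes $\langle p,h_S\rangle_g$, where $p$ is the polynomial part of $fy$ at $x=\infty$. Near $z=\infty$ we have $\sqrt{1-4R/x}=\frac{z-1}{z+1}$, so
\[
fy=qR\,(2\cosh\alpha-z-z^{-1})(z^\ell-z^{-\ell}).
\]
The polynomial part of $z^j-z^{-j}$ is $e_j$ for $j\geq1$, and it is zero for $j=0$.

\item \emph{Terms joining two holes.} We have
\[
f\,\frac{\dd e_m}{\dd x}=\frac mR\cdot\frac{e_{\ell+m}-e_{|\ell-m|}}{e_1-2}\qquad\text{and}\qquad\frac{e_j-2}{e_1-2}=\sum_{a\in\Z}(j-|a|)_+\,z^a.
\]

\item \emph{The remaining terms.} The quotient $\frac{e_j(z)-e_j(w)}{e_1(z)-e_1(w)}$ is the sum of $z^aw^b$ over all integers with $|a|+|b|<j$ and $a+b\equiv j-1\pmod 2$. Summing over the terms of $f$, with $x'=x(w)$, gives
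\[
\frac{f(x)-f(x')}{x-x'}=\frac1R\sum_{a,b\in\Z}(\ell-|a|-|b|)_+\,z^aw^b.
\]
\end{itemize}
Constant arguments contribute nothing once the discs have been removed. Multiply by $R$ and use \eqref{eq:chebyshev}.
\end{proof}

\subsection{Large genus}

Write $\chi=2g-2+k$ and suppose that $\chi>0$. Then $d=\frac52(g-1)+k$ is positive and $4d=5\chi-k$. Equations \eqref{eq:digons} and \eqref{eq:alpha}, together with Proposition~\ref{prop:tg}, give
\begin{equation}\label{eq:v}
\lim_{q\to1/12}\alpha^{5\chi-k}\,\hN_{g,k}(1,\ldots,1)=v_{g,k}:=\tfrac12\,t_g\,36^d\,\Gamma(d).
\end{equation}
By Stirling's formula, $v_{g,k}$ is asymptotic to $(90g)^kg^{-3}(45g/e)^{2g}$ times a constant independent of $k$. Hence there is $\kappa>0$ such that, for each fixed $k$ and $g\to\infty$,
\begin{equation}\label{eq:A}
v_{g,k}\sim\kappa\,2^kA_\chi,\qquad\text{where }A_\chi=\left(\frac{45}2\right)^{\chi}\frac{\Gamma(\chi)}{\sqrt\chi}.
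\end{equation}
From now on, $C$ denotes a constant that may change from line to line. We have $\Gamma(i)\Gamma(\chi-i)=\Gamma(\chi-1)/\binom{\chi-2}{i-1}$ and $i(\chi-i)\geq\chi-1$. Therefore, for $\chi\geq 2$,
\begin{equation}\label{eq:convolution}
\sum_{i=1}^{\chi-1}A_iA_{\chi-i}\leq CA_{\chi-1}\qquad\text{and}\qquad A_{\chi-1}\leq\frac{C}{\chi}A_\chi.
\end{equation}

\begin{definition}
The weight $q$ is \emph{near-critical for $g$} if $\alpha\leq1/g$ and the ratio $\alpha^{5\chi-k}\hN_{h,k}(1,\ldots,1)/v_{h,k}$ is within $1/g$ of $1$ for all $h,k\leq g$ with $\chi=2h-2+k>0$.
\end{definition}

By \eqref{eq:v}, this holds for all $q$ sufficiently close to $\frac1{12}$. The following estimates parallel those of Mirzakhani \cite{Mir2} for Weil--Petersson volumes. Much finer results on those volumes are now known \cite{LX,WLQ}, but we do not use them.

\begin{proposition}\label{prop:sinh}
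Fix $k\geq0$. Let $g$ be large, let $q$ be near-critical for $g$, and let $h\leq g$ with $\chi=2h-2+k>0$.
\begin{itemize}
\item[(i)] For all $\bl$, we have $\alpha^{5\chi}\hN_{h,k}(\bl)\leq CA_\chi\prod_i\sinh(\alpha\ell_i)$, where $C$ depends only on $k$.
\item[(ii)] Fix $L>0$. As $g\to\infty$, uniformly for $h\geq g/2$ and $\alpha\ell_i\leq L$,
\[
\alpha^{5\chi}\hN_{h,k}(\bl)=(1+o(1))\,\kappa\,2^kA_\chi\prod_{i=1}^k\sinh(\alpha\ell_i).
\]
\end{itemize}
\end{proposition}

\begin{proof}
For $k=0$ both claims follow from \eqref{eq:A}. For $k\geq1$, put $s(\ell)=\sinh(\alpha\ell)/\sinh\alpha$. Solving the difference equation in Proposition~\ref{prop:recursion} gives
\begin{equation}\label{eq:solve}
\hN_{h,k}(\ell,\bm m)=s(\ell)\,\hN_{h,k}(1,\bm m)-\frac1{qR^2}\sum_{r=1}^{\ell-1}s(\ell-r)\,F_{h,k}(r,\bm m).
\end{equation}
Now $F_{h,k}\geq0$ and $\hN_{h,k}$ is symmetric. Hence $\hN_{h,k}(\bl)\leq\hN_{h,k}(1,\ldots,1)\prod_is(\ell_i)$, and (i) follows from \eqref{eq:A}.

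For (ii), suppose that all arguments are at most $L/\alpha$, and apply (i) to each term of $F_{h,k}$. The coefficients in the sum that joins hole $j$ add up to at most $Cm_j\alpha^{-2}$. The same is true of the terms containing $\hN_{0,2}(\,\cdot\,,m_j)$. The coefficients of the other terms add up to at most $C\alpha^{-3}$. In each term the values of $\chi$ add up to $\chi-1$. Using \eqref{eq:convolution} for the products, we obtain
\[
F_{h,k}(r,\bm m)\leq C\alpha^{-3}\,\alpha^{-5(\chi-1)}A_{\chi-1}\prod_j\alpha m_j.
\]
We also have $s(\ell)\leq C\ell$ and $1/(qR^2)=2\cosh\alpha+1\leq C$. So the last term of \eqref{eq:solve} has size at most $C\alpha^{-5\chi}A_{\chi-1}\,\alpha\ell\prod_j\alpha m_j$. Applying \eqref{eq:solve} to each argument in turn gives
\[
0\leq\hN_{h,k}(1,\ldots,1)\prod_is(\ell_i)-\hN_{h,k}(\bl)\leq C\alpha^{-5\chi}A_{\chi-1}\prod_i\alpha\ell_i.
\]
This is a relative error of $O(1/g)$ by \eqref{eq:convolution}, so (ii) follows from \eqref{eq:A}.
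\end{proof}

\section{The integration formula}\label{sec:integration}

\subsection{Taut systems}

Let $\Sigma$ be a closed surface of genus $g\geq2$ with fundamental group $\pi$. A tilde denotes the preimage in the universal cover $\widetilde\Sigma$.

A \emph{multicurve} $\Gamma=(\gamma_1,\ldots,\gamma_k)$ is a list of isotopy classes of disjoint, oriented, non-contractible simple closed curves, no two of which are parallel. Its \emph{type} is its orbit under homeomorphisms. It \emph{separates} if its complement is disconnected.

Let $T$ be the tree dual to the lifts of $\Gamma$, with edges of length one. The group $\pi$ acts on $T$, and the edge stabilisers are the conjugates of the groups $\langle\gamma_i\rangle$. A closed curve \emph{crosses} $\Gamma$ if it cannot be homotoped off $\Gamma$, or equivalently if it fixes no point of $T$.

\begin{definition}
Let $D$ be a diagram on $\Sigma$, not necessarily cellular.
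\begin{itemize}
\item A \emph{system} for $(D,\Gamma)$ is a union $c$ of disjoint simple closed curves consisting of $j_i+1\geq1$ representatives of each $\gamma_i$. We require a crossing of $D$ in each annulus between consecutive representatives. The \emph{dimension} of $c$ is $\sum j_i$.
\item The system is \emph{taut} if cutting along it leaves a pruned cellular diagram on every piece, including these annuli.
\item The pair $(D,\Gamma)$ is \emph{admissible} if it has a taut system.
\end{itemize}
A \emph{$D$-isotopy} is an isotopy through homeomorphisms preserving $D$. The group $\Aut(D,\Gamma)$ consists of the homeomorphisms that preserve $D$, its colouring and each $\gamma_i$, modulo $D$-isotopy.
\end{definition}

We call the components of $\widetilde c$ \emph{lines}.

\begin{lemma}\label{lem:taut}
Let $c$ be a taut system for $(D,\Gamma)$.
\begin{itemize}
\item[(i)] A path between two points of a line is at least as long as the segment of the line between them. Each component of $c$ has positive length and is shortest in its homotopy class in $\Sigma$.
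\item[(ii)] Every component of $\widetilde D$ is unbounded, so every region of $\widetilde D$ is simply connected.
\item[(iii)] Every non-contractible closed curve of length zero crosses $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose first that the path stays in one lift of a piece $P$, and that its ends lie on a lift of a boundary curve $c_0$. Assume that it is shorter than the segment. Completing it along the line gives, for some $m$, a closed curve of winding number $m$ and length less than $m|c_0|$ in the annular cover of $P$ belonging to $c_0$. Smooth its double points compatibly with the orientation. This yields simple closed curves, at least $m$ of which wind once around the annulus. Each of these has length at least $|c_0|$ because $P$ is pruned, which is a contradiction.

For a general path, recall that the lifted pieces are arranged in a tree. Among those that the path enters, take one farthest from the given line. The path enters and leaves this piece through the same line, so these excursions can be replaced by segments of that line without increasing the length. Repeating this proves the first claim.

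If $\beta$ is homotopic to $c_0$, it follows that $m|c_0|\leq m|\beta|+O(1)$ as $m\to\infty$, so $|c_0|\leq|\beta|$. Finally, $|c_0|>0$ because the pieces are cellular.

(ii) The graph $D\cup c$ is connected, since its complement consists of discs. So each component of $\widetilde D$ meets a line. A bounded component would be surrounded by a curve of length zero. That curve would join the ends of a segment of positive length, contrary to (i).

(iii) Suppose that such a curve does not cross $\Gamma$. Among homotopic curves of length zero, choose one that meets $c$ least often. It must meet $c$, since otherwise it lies in a disc. As it fixes a point of $T$, its lift contains an arc in one piece with both ends on the same line. By (i), the segment between these ends has length zero. Rerouting the curve along the far side of this segment removes two intersections, which is a contradiction.
\end{proof}

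\subsection{The complex of taut systems}

Fix an admissible pair $(D,\Gamma)$. Let $\mathcal U$ be the space of $\pi$-equivariant maps from the crossings of $\widetilde D$ to the metric tree $T$. Choosing one lift of each crossing identifies $\mathcal U$ with $T^{n(D)}$, which we give the $\ell^2$ product metric. Define
\[
E(u)=\sum_{\text{edges }vv'\text{ of }D}d_T\big(u(\widetilde v),u(\widetilde v')\big)+\sum_{\text{circles of }D}(\text{translation length in }T),
\]
where $\widetilde v\widetilde v'$ is any lift of the edge. Distance in a tree is convex, so $E$ is convex.

The orientation of $\gamma_i$ identifies each edge of $T$ dual to it with $[0,1]$. We divide $\mathcal U$ into open cells by recording two things:
\begin{itemize}
\item the vertex or open edge of $T$ that contains each $u(\widetilde v)$;
\item for each $i$, the order, with ties, of the coordinates of the crossings sent into open edges dual to $\gamma_i$.
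\end{itemize}
The cells are products of simplices, and $E$ is affine on each of them.

Given a system, assign positive weights with sum one to the representatives of each $\gamma_i$. The weighted tree dual to the lines is then $T$. Sending each lifted crossing to the piece that contains it defines a point of $\mathcal U$. As the weights vary, this point sweeps out one open cell. The cell has the same dimension as the system and depends only on its $D$-isotopy class.

\begin{proposition}\label{prop:complex}
The minimum of $E$ is $\sum_i|\gamma_i|$, and the set $K$ on which it is attained is a convex subcomplex of $\mathcal U$. The construction above is a bijection from $D$-isotopy classes of taut systems to open cells of $K$.
\end{proposition}

\begin{proof}
\emph{The minimum.} Let $u\in\mathcal U$, and subdivide $T$ at the image of $u$ to obtain a tree $T'$. Triangulate $\Sigma$ with $D$ in the $1$-skeleton. Extend $u$ to an equivariant map $f:\widetilde\Sigma\to T'$ that sends vertices to vertices, sends edges to geodesics, and folds triangles onto tripods. We may choose $f$ so that each edge of $\widetilde D$ goes monotonically onto a geodesic, and each lifted circle goes monotonically onto its axis or to a fixed vertex.

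For an edge $e$ of $T'$, the preimage of its midpoint projects to a closed $1$-manifold $\tau_e\subset\Sigma$. Different orbits of edges give disjoint $1$-manifolds, and
\begin{equation}\label{eq:tracks}
E(u)=\sum_{e\in T'/\pi}\operatorname{len}(e)\,|\tau_e|.
\end{equation}

Suppose that $e$ is dual to $\gamma_i$. Regard $\tau_e$ as lying in the open annulus $\widetilde\Sigma/\Stab(e)$. Give each other point of the annulus a sign, according to the side of the midpoint to which $f$ sends it. We compare these signs with those given by the standard map $f_0:\widetilde\Sigma\to T$, for which the preimage of the midpoint is a single lift of $\gamma_i$.

Both maps send a compact fundamental domain $\Omega$ into some finite subtree. The signs can differ on a translate $h\Omega$ only if $h^{-1}e$ meets this subtree in an edge, and this leaves finitely many cosets $\Stab(e)h$. So the signs agree outside a compact subset of the annulus, and its two ends have opposite signs. Thus $\tau_e$ contains a core curve of the annulus, and $|\tau_e|\geq|\gamma_i|$. By \eqref{eq:tracks}, $E(u)\geq\sum_i|\gamma_i|$.

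If $u$ comes from a weighted taut system, then $E(u)$ is at most the weighted length of the system. This is $\sum_i|\gamma_i|$ by Lemma~\ref{lem:taut}(i). So equality holds, and it follows that no lifted edge or circle of $D$ meets a line twice. The set $K$ is convex because $E$ is convex. It is a subcomplex because $E$ is affine on cells.

\emph{Surjectivity.} Let $u\in K$. Then each $\tau_e$ consists of one core curve of length $|\gamma_i|$ and possibly some curves of length zero. The latter are not core curves, so they bound discs in the annulus. By Lemma~\ref{lem:taut}(ii), these discs miss the diagram. Hence the sign of a crossing is the side of the core curve on which it lies. In particular, parallel core curves occur in the order prescribed by $T'$, with a crossing between any two. So the core curves form a system $c$ whose cell contains $u$.

The curves of $c$ are shortest in their classes, so it remains to check that the pieces are cellular. A simple closed curve disjoint from $D\cup c$ is contractible by Lemma~\ref{lem:taut}(iii). The disc it bounds contains no component of $c$, and it contains no component of $D$ by Lemma~\ref{lem:taut}(ii). Thus the complement of $D\cup c$ consists of discs, and $c$ is taut.

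\emph{Injectivity.} Take two taut systems with the same cell. The lines of both are indexed by the edges of $T'$. A lifted edge or circle of $D$ meets exactly the lines along the corresponding geodesic or axis in $T'$, once each and in order. After a $D$-isotopy, corresponding lines therefore meet $\widetilde D$ at the same points.

By Lemma~\ref{lem:taut}(i) and (ii), a line meets a region of $\widetilde D$ in at most one arc, and that region is simply connected. So in each region of $D$, the two families of disjoint arcs are homotopic relative to their endpoints, arc by arc. They are then ambient isotopic relative to the boundary of the region \cite[Section 1.2]{FM}.
\end{proof}

\begin{lemma}\label{lem:extend}
If $D$ is cellular, then $(D,\Gamma)$ is admissible for every $\Gamma$. If $(D,\Gamma)$ is admissible and the multicurve $\Gamma'$ extends $\Gamma$, then $(D,\Gamma')$ is admissible.
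\end{lemma}

\begin{proof}
In the second case, first cut along the taut system given by a vertex of $K$. In both cases we must then cut a cellular diagram along some new curves. Choose shortest representatives of these curves with the least total number of double points.

A curve that is homotopic to a simple curve, but is not simple, bounds an embedded monogon or bigon \cite[Theorem 2.7]{HS}. Two simple curves that intersect, but can be made disjoint, bound a bigon \cite[Proposition 1.7]{FM}. Deleting a monogon or exchanging the sides of a bigon preserves the homotopy classes, does not increase the total length, and reduces the number of double points. So our representatives are simple and disjoint. They cut the regions along arcs, so the new pieces are cellular. The new pieces are pruned by minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:integration}]
Consider the triples $(D,\Gamma,c)$, up to homeomorphism, in which $c$ is a taut system and $\Gamma$ has the given type and lengths. Give such a triple the weight $(-1)^{\dim c}q^{n(D)}/|\Aut(D,c)|$. Here $\Aut(D,c)$ is the finite group of automorphisms of the map $D\cup c$ that preserve colours, labels and the orientation of $c$. Only finitely many triples have a given number of crossings. We compute the total weight in two ways.

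\emph{Cutting along $c$.} A triple consists of pruned diagrams on the pieces, together with a gluing along each curve of $c$. Two boundaries of length $2\ell$ have $\ell$ gluings that respect the colours. By Proposition~\ref{prop:pruning}, the pruned annuli with at least one crossing have total weight $(R^{2\ell}-1)/\ell$. So the class $\gamma_i$ contributes
\[
\sum_{j\geq0}(-1)^j\,\ell_i^{\,j+1}\left(\frac{R^{2\ell_i}-1}{\ell_i}\right)^j=\frac{\ell_i}{R^{2\ell_i}}
\]
as a formal series in $q$. The total weight is therefore the right side of the theorem.

\emph{Forgetting $c$.} Fix an admissible pair and let $G=\Aut(D,\Gamma)$. This group acts on $\mathcal U$ by isometries and preserves $K$. By Proposition~\ref{prop:complex}, the triples over the pair correspond to the orbits of open cells $\sigma$ of $K$. The group $\Aut(D,c)$ maps onto the stabiliser $G_\sigma$. This map is injective, because a non-trivial periodic homeomorphism of $\Sigma$ is not isotopic to the identity. So we must show that
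\begin{equation}\label{eq:euler}
\sum_{\sigma\in K/G}\frac{(-1)^{\dim\sigma}}{|G_\sigma|}=\frac1{|G|}.
\end{equation}

We claim that $G$ has a subgroup $B\cong\Z^m$ of finite index, for some $m\geq 0$. Assume this for the moment. Then $B$ acts freely on the cells of $K$, and $K$ is contractible because it is convex. So $K/B$ is a finite complex with the homotopy type of an $m$-torus. The left side of \eqref{eq:euler} is the Euler characteristic of $K/B$ divided by $[G:B]$. This equals $1/|G|$ if $m=0$ and $0$ otherwise, as required.

It remains to prove the claim. The action on $K$ has finite stabilisers and finitely many orbits of cells, so $K$ is locally finite. It is also a complete geodesic space, so its bounded subsets contain finitely many vertices. Hence any subgroup of $G$ that fixes a point of $\mathcal U$ is finite.

Let $G_0\leq G$ be the subgroup of finite index that fixes every crossing and every half-edge. Consider a component $D'$ of $D$ that has a crossing. Choose a component $\widetilde D'$ of its preimage, with stabiliser $H\leq\pi$. If $H$ fixed a point of $T$, then the edges of $D'$ would contribute zero to $E$ at every minimiser. This is impossible, since $D'$ meets any taut system and no lifted edge meets a line twice. As $H$ is finitely generated, it therefore contains an element $h$ that translates along an axis in $T$ \cite[I.6.5]{Ser}.

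Each element of $G_0$ has a unique lift that fixes the crossings of $\widetilde D'$. This lift commutes with $h$, so it translates the axis by an integer. We obtain one homomorphism $G_0\to\Z$ for each $D'$. Their common kernel fixes a point of $\mathcal U$: lift the crossings of each $D'$ into $\widetilde D'$, and send these lifts to a point of the chosen axis. So the common kernel is finite. Thus $G_0$ is an extension of some $\Z^m$ by a finite group, and the claim follows.
\end{proof}

\section{The length spectrum}\label{sec:spectrum}

\subsection{Random quadrangulations}

Let $q$ be near-critical for $g$. Choose a cellular diagram $D$ on $\Sigma$ with probability $q^{n(D)}/(|\Aut D|\,M_{g,0})$. Define the \emph{mass} of a set of admissible pairs to be
\[
\frac1{M_{g,0}}\sum_{(D,\Gamma)}\frac{q^{n(D)}}{|\Aut(D,\Gamma)|}.
\]
By Lemma~\ref{lem:extend}, the expected number of multicurves with a given property is the mass of the cellular pairs with that property.

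\begin{lemma}\label{lem:separating}
The admissible pairs in which $\Gamma$ has $k$ components, separates, and has total length at most $L/\alpha$ have mass at most $CL^ke^L/g$ for large $g$. The constant depends only on $k$.
\end{lemma}

\begin{proof}
The right side of Theorem~\ref{th:integration} equals $\prod_i\ell_i^{-1}\prod_P\hN_{g_P,k_P}(\bl_P)$, and the numbers $\chi_P=2g_P-2+k_P$ add up to $2g-2$. By Proposition~\ref{prop:sinh}, one type of multicurve therefore has mass at most
\[
C\,\frac{\prod_PA_{\chi_P}}{A_{2g-2}}\sum_{2\alpha\sum\ell_i\leq L}\ \prod_{i=1}^k\frac{\sinh^2(\alpha\ell_i)}{\ell_i}.
\]
The sum is at most $L^ke^L$, because $\sinh^2t\leq te^{2t}$. A type is determined by its dual graph, for which there are boundedly many choices, and by the numbers $\chi_P$. There are at least two pieces, so \eqref{eq:convolution} bounds the sum of $\prod_PA_{\chi_P}$ by $CA_{2g-2}/g$.
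\end{proof}

The next lemma is standard; compare the tangles of Monk and Thomas \cite{MT}.

\begin{lemma}\label{lem:tangle}
Let $\Theta\subset\Sigma$ be a connected graph that meets $D$ in $|\Theta|$ points. If the image of $\pi_1(\Theta)$ in $\pi$ is cyclic, then $\Theta$ lies in a disc or an annulus. Otherwise, every neighbourhood of $\Theta$ contains a subsurface $Y$ of Euler characteristic $-1$ whose boundary curves are non-contractible and have total length at most $2|\Theta|$.
\end{lemma}

\begin{proof}
Suppose that $\Theta$ does not lie in a disc. A regular neighbourhood of $\Theta$, with its complementary discs filled in, is then $\pi_1$-injective. If its group is cyclic, it is an annulus.

Otherwise, a spanning tree of $\Theta$ gives one generator of the image for each remaining edge. Abelian subgroups of $\pi$ are cyclic, so two of these generators fail to commute. Let $Y$ be a thin neighbourhood of the tree and these two edges. It is a pair of pants or a one-holed torus. If one of its boundary curves were contractible, then the image of $\pi_1(Y)$ would be abelian.
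\end{proof}

Since $g\geq2$, any multicurve that contains the classes of $\partial Y$ separates.

\begin{proposition}\label{prop:poisson}
Let $g\to\infty$ with $q$ near-critical for $g$.
\begin{itemize}
\item[(i)] The length spectrum of $D$, multiplied by $\alpha$, converges in distribution to $\mathcal P$.
\item[(ii)] For $L\geq1$, the primitive classes of length at most $L/\alpha$ are simple, non-separating and pairwise disjoint, except with probability at most $CL^3e^{4L}/g$.
\end{itemize}
\end{proposition}

\begin{proof}
Call a diagram \emph{good} if it is cellular and has no separating multicurve with at most three components and total length at most $4L/\alpha$. By Lemma~\ref{lem:separating}, $D$ is good except with probability at most $CL^3e^{4L}/g$.

A primitive class that is not simple cannot lie in an annulus. Neither can the union of two simple curves that cross. Apply Lemma~\ref{lem:tangle} to a shortest representative in the first case, and to the union of two shortest representatives in the second. This shows that neither case occurs among the classes of length at most $L/\alpha$ in a good diagram, which proves (ii).

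For (i), fix $L\geq1$ and intervals $I_1,\ldots,I_k\subset[0,L]$. Consider the admissible pairs with $k$ components such that $\alpha|\gamma_i|\in I_i$ for each $i$. Those in which $\Gamma$ separates have mass $O(1/g)$. The others form a single type. By Theorem~\ref{th:integration} and Proposition~\ref{prop:sinh}(ii), their mass is
\begin{equation}\label{eq:mainterm}
\sum_{2\alpha\ell_i\in I_i}\frac{\hN_{g-k,2k}(\ell_1,\ell_1,\ldots,\ell_k,\ell_k)}{\ell_1\cdots\ell_k\;\hN_{g,0}}\ \longrightarrow\ 4^k\prod_{i=1}^k\int_{I_i}\frac{\sinh^2(t/2)}{t}\,\dd t.
\end{equation}

We claim that the pairs in which $D$ is not good contribute $O(1/g)$ to \eqref{eq:mainterm}. It suffices to extend $\Gamma$, in each such pair, to a separating multicurve $\Gamma'$ with at most $k+3$ components and total length at most $(k+12)L/\alpha$. Indeed, $(D,\Gamma')$ is then admissible by Lemma~\ref{lem:extend}. It determines $(D,\Gamma)$, and its automorphism group is a subgroup of $\Aut(D,\Gamma)$. So the claim will follow from Lemma~\ref{lem:separating}. There are two cases.

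\begin{itemize}
\item \emph{Some closed curve of length at most $4L/\alpha$ crosses $\Gamma$.} Take a taut system of dimension zero. The curve contains an arc whose lift joins two distinct lines within one lifted piece. The stabilisers of these two lines generate a non-cyclic group. Let $\Theta$ be the union of the arc and the boundary curves at its ends, pushed slightly into the piece. Then $|\Theta|\leq6L/\alpha$. Obtain $\Gamma'$ by adding the classes of $\partial Y$ from Lemma~\ref{lem:tangle}.

\item \emph{No such curve crosses $\Gamma$.} By Lemma~\ref{lem:taut}(ii) and (iii), every region of $D$ is then simply connected. So $D$ is cellular, and it has a separating multicurve with at most three components and total length at most $4L/\alpha$. These components do not cross $\Gamma$, and we add them to obtain $\Gamma'$.
\end{itemize}

On a good diagram, each ordered $k$-tuple of distinct unoriented primitive classes of length at most $L/\alpha$ gives exactly $2^k$ multicurves. Consider the point process that equals the rescaled spectrum when $D$ is good and is empty otherwise. We have shown that its $k$th factorial moment measure, evaluated on $I_1\times\cdots\times I_k$, tends to
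\[
2^k\prod_{i=1}^k\int_{I_i}\frac{\sinh^2(t/2)}{t}\,\dd t=\prod_{i=1}^k\int_{I_i}\frac{\cosh t-1}{t}\,\dd t.
\]
These are the factorial moments of the Poisson process with intensity \eqref{eq:intensity}. The method of moments gives convergence to $\mathcal P$, and $D$ is good with probability tending to one.
\end{proof}

\subsection{Brownian surfaces}

It remains to pass to the scaling limit. Gromov--Hausdorff convergence controls the length spectrum here because the limit has the same genus as the quadrangulations.

\begin{lemma}\label{lem:GH}
Let $X$ be a geodesic space homeomorphic to $\Sigma$. Let $X_j$ be quadrangulations of $\Sigma$, rescaled so that their edge lengths tend to zero, whose vertex sets converge to $X$ in the Gromov--Hausdorff topology. Then for large $j$ there are homeomorphisms $X_j\to X$ and numbers $\eta_j\to0$ such that the lengths $\lambda,\lambda'$ of any two corresponding homotopy classes satisfy
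\[
\lambda'\leq\lambda+\eta_j(1+\lambda)\qquad\text{and}\qquad\lambda\leq\lambda'+\eta_j(1+\lambda').
\]
In particular, the length spectrum of $X$ is locally finite and is the limit of those of the $X_j$.
\end{lemma}

\begin{proof}
By compactness, there is $r>0$ such that every loop in a ball of radius $10r$ is contractible in $X$. Let $\varepsilon\leq r/10$. For large $j$, the edges of $X_j$ are shorter than $\varepsilon$. There are also a map $\phi$ from its vertices to $X$ and a map $\psi$ in the opposite direction, each changing distances by at most $\varepsilon$, with $d(\phi\psi(x),x)\leq\varepsilon$. Extend $\phi$ over the edges by geodesics. It then extends over the faces, because their boundaries have small images.

Cut a closed walk of length $\lambda$ into at most $1+\lambda/r$ paths of length at most $2r$. The image of each path lies in a ball of radius $3r$, so it is homotopic to a geodesic with the same ends. Hence the image of the walk is homotopic to a loop of length at most $\lambda+\varepsilon(1+\lambda/r)$.

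Conversely, cut a loop of length $\lambda'$ in $X$ into at most $1+\lambda'/r$ arcs of length at most $r$. Apply $\psi$ to their ends and join the images by shortest walks. This gives a closed walk of length at most $\lambda'+\varepsilon(1+\lambda'/r)$. By the choice of $r$, its image under $\phi$ is homotopic to the loop.

Every based loop in $X$ is homotopic to a piecewise geodesic one, so the same construction shows that $\phi$ is surjective on fundamental groups. Surface groups are finitely generated and residually finite \cite{Hem}, and hence Hopfian. So $\phi$ induces an isomorphism. By the Dehn--Nielsen--Baer theorem \cite[Theorem 8.1]{FM}, it is homotopic to a homeomorphism, which we allow to reverse orientation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $g$ and let $q\to\frac1{12}$. By Proposition~\ref{prop:tg}, $(1-12q)\,n(D)$ converges in distribution to a gamma variable $Z_g$ with shape $\frac52(g-1)$ and scale one. Given $n(D)=n$, the map dual to $D$ is a uniform rooted quadrangulation with its root forgotten. By \eqref{eq:alpha}, $\frac89\alpha^4n(D)$ converges in distribution to $32Z_g$. So Theorem~\ref{th:BM} shows that this quadrangulation, with edges of length $\alpha$, converges in distribution to
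\[
S_g'=(32Z_g)^{1/4}\,S_g,
\]
where $Z_g$ is independent of $S_g$. By Skorokhod's theorem we may take the convergence to be almost sure along any sequence of values of $q$, and then Lemma~\ref{lem:GH} applies.

In particular, the rescaled spectrum of $D$ converges in distribution to that of $S_g'$. Fix a metric for convergence in distribution of point processes. For each $g$, choose a near-critical $q$ for which these two laws are within $1/g$ of each other. Proposition~\ref{prop:poisson}(i) then shows that $(32Z_g)^{1/4}\,\Xi_g$ converges to $\mathcal P$. Since $32Z_g/(80g)\to1$ in probability, part (i) follows.

For (ii), take $\delta<\delta'<\frac14$. Suppose that some primitive classes of $S_g'$ of length less than $\delta'\log g$ violate the conclusion. By Lemma~\ref{lem:GH}, the corresponding classes in the approximating quadrangulations eventually do the same. By Fatou's lemma and Proposition~\ref{prop:poisson}(ii), this has probability at most $C(\log g)^3g^{4\delta'-1}$, which tends to zero. Using $32Z_g/(80g)\to1$ once more completes the proof.
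\end{proof}

\begin{remark}
We have shown that the non-cellular pairs are negligible only as $g\to\infty$. It is natural to ask whether they also disappear in the scaling limit at fixed genus, and whether Theorem~\ref{th:integration} then yields an exact integration formula on each $S_g$. We leave this question open.
\end{remark}

\end{document}
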